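# Global regularity of two-dimensional hydroelastic waves up to self-contact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one or two ideal fluids in the plane, bounded by an infinite elastic sheet with the geometrically nonlinear bending law of Plotnikov and Toland. We prove that smooth solutions of any size stay smooth as long as the chord-arc constant of the sheet stays bounded. This holds for all densities and for either sign of gravity and tension. It follows that solutions exist for all time below explicit energy thresholds. No weighted decay or smallness of higher norms is assumed.

## 1. Introduction

### 1.1 The equations

Two incompressible inviscid fluids in irrotational motion fill the regions $\Omega_1(t)$ below and $\Omega_2(t)$ above an infinite curve. Their densities satisfy $\rho_1,\rho_2\ge0$ and $\rho_1+\rho_2=1$. Put $A=\rho_1-\rho_2$. The case $A=1$ describes water under an ice sheet. The curve is a massless elastic sheet, across which the pressure jumps according to the law of [PT]:
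$$p_1-p_2=\sigma(\kappa_{ss}+\tfrac12\kappa^3)-\tau\kappa,\qquad \sigma>0.$$

We parametrize the curve $z(t,s)\in\mathbb C$ by arclength, as in [HLS], and write $z_s=e^{i\theta}$, $\kappa=\theta_s$, $\eta=\operatorname{Im}z$. The conjugate velocity is
$$w(\zeta)=\frac1{\pi i}\int\frac{\gamma(s)\,ds}{\zeta-z(s)},$$
with $\gamma$ real. The velocity potential in $\Omega_j$ is $\phi_j$. Define
$$\mathcal Cf(s)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{z_s(s)f(s')}{z(s)-z(s')}\,ds',\qquad U+im=\mathcal C\gamma,\qquad \mu=\gamma+Am.$$
The normal velocity is $U$, the tangential velocities are $m\pm\gamma$, and $\mu=\partial_s(\rho_1\phi_1-\rho_2\phi_2)$. The curve moves by $z_t=(V+iU)z_s$, where $V=\int_{-\infty}^s\kappa U$.

Let $g$ be $A$ times the acceleration of gravity. The kinematic condition and Bernoulli's law read
$$\begin{aligned}\theta_t&=U_s+V\kappa,\\ \mu_t&=\partial_s\big[V\mu+W-\sigma(\kappa_{ss}+\tfrac12\kappa^3)+\tau\kappa\big]-g\sin\theta,\end{aligned}\tag{1.1}$$
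where $W=\frac A2(U^2-m^2-\gamma^2)-m\gamma$. The energy is
$$E=\sum_j\frac{\rho_j}2\int_{\Omega_j}|w|^2+\frac\sigma2\int\kappa^2\,ds+\tau\int(1-\cos\theta)\,ds+gY,\qquad Y=\frac12\int\eta^2\cos\theta\,ds.$$

Write $H^\infty=\bigcap_kH^k(\mathbb R)$. A *smooth state* is one with $\theta,\mu\in H^\infty$, $\eta\in L^2$, $\mu\in\dot H^{-1/2}$, and
$$\mathrm{CA}(z):=\sup_{s\ne s'}\frac{|s-s'|}{|z(s)-z(s')|}<\infty.$$
For $\theta\in H^\infty$, the last condition says exactly that the curve does not touch itself. A *solution* is a family of smooth states that solves (1.1) and is $C^1$ in time with values in $H^\infty\times H^\infty$.

### 1.2 Results

**Theorem 1.** *Let $\sigma>0$, $\tau,g\in\mathbb R$ and $|A|\le1$. Every smooth state generates a unique maximal solution on an interval $[0,T^*)$, and $E$ is conserved. Either $T^*=\infty$, or*
$$\limsup_{t\uparrow T^*}\mathrm{CA}(z(t))=\infty.$$

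Thus no singularity of the curvature, the velocity or their derivatives can form while the sheet stays away from self-contact. The sheet may overturn and the data may be arbitrarily large.

**Theorem 2.** *Suppose that one of the following holds.*

*(a) $\tau>0$, $g\ge0$ and $E<8(2-\sqrt2)\sqrt{\sigma\tau}$.*

*(b) $g>0$, $\tau\ge0$, $\|\theta(0)\|_\infty<\pi/2$ and $E<4(g\sigma^3/27)^{1/4}$.*

*Then the solution exists and is smooth for all $t\in\mathbb R$. Each Sobolev norm grows at most exponentially.*

The proof uses dispersion on the line and does not cover periodic waves. We do not treat sheets with mass or uniqueness for rough data. We do not decide whether self-contact actually occurs.

### 1.3 Previous results

For the nonlinear bending law, the known Cauchy theory is local in time.

- Ambrose and Siegel [AS] proved local well-posedness for periodic waves. Liu and Ambrose added mass [LA1] and studied the limit of zero mass and bending [LA2]. Wang and Yang [WaY] treated three dimensions.
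- Yang [Y] proved a cubic lifespan bound for small data.
- Wan and Yang [WY] have the lowest regularity result, for one fluid. It corresponds to $\kappa\in H^{5/4+}$, and its continuation criterion requires about one derivative of $\kappa$ in $L^2_tL^4$. The energy controls only $\kappa\in L^2$.

Global results are known for a different model, in which the surface is a graph governed by a *linear* beam equation with mass. Alazard, Kukavica and Tuffaha [AKT] constructed global weak solutions. Alazard, Shao and Yang [ASY] proved global well-posedness on the line by reducing to a semilinear Schrödinger equation. As [WY] points out, the nonlinear law instead gives a quasilinear system of order $5/2$.

To my knowledge, no global existence theorem for the Cauchy problem (1.1) was known, even for small data.

### 1.4 Method

The energy lies half a derivative above scaling. After rescaling, it therefore suffices to propagate regularity for unit time when the energy is small. The slope remains large.

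We combine a normal form [S] with interaction Morawetz estimates [CKSTT, PV]. The bootstrap for translated bilinear $L^2$ bounds, based on density-flux identities, follows ideas of Ifrim and Tataru [IT1, IT2]. Two further difficulties arise here. The long-range part of $\mathcal C$ is not perturbative (Section 5), and the energy does not bound $V$ (Lemma 6.4).

Rescaling time, we take $\sigma=1$ except when computing the thresholds in Theorem 2. The Hilbert transform $H$ has symbol $-i\operatorname{sgn}\xi$, so $H\partial_s=|D|$.

## 2. Local theory

Put
$$q(s,s')=\frac{z(s)-z(s')}{s-s'}=\int_0^1e^{i\theta(s'+\lambda(s-s'))}\,d\lambda.$$
Then $1/\mathrm{CA}\le|q|\le1$, and $q\to1$ at infinity in $\mathbb R^2$. Let $\ell$ be the continuous logarithm of $q$ that vanishes at infinity, so that $\ell(s,s)=i\theta(s)$. Let $\mathcal K$ and $\mathcal L$ be the operators with kernels $\partial_s\ell/\pi$ and $-\partial_{s'}\ell/\pi$. Then
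$$\mathcal C=H+\mathcal K=e^{i\theta}(H+\mathcal L)e^{-i\theta},\qquad \partial_s\mathcal L=\mathcal K\partial_s,\qquad \mathcal C^2=-1.\tag{2.1}$$
The last identity is the classical consequence of the Plemelj formulas.

**Lemma 2.1.** *Let $k\ge1$, $\theta\in H^{k+3/2}$ and $\mathrm{CA}<\infty$. Then $\mathcal K$ is compact on $L^2$. It maps $H^{-1}\to H^k$, $L^2\to H^{k+1}$ and $H^1\to H^{k+3/2}$. These operators depend smoothly on $\theta$, with bounds depending only on $\|\theta\|_{H^{k+3/2}}$ and $\mathrm{CA}$.*

*Proof.* A derivative of $q$ of order $j\ge1$ has the form $\int_0^1P(\lambda)(e^{i\theta})^{(j)}(s'+\lambda(s-s'))\,d\lambda$, with $P$ a polynomial. By Plancherel's theorem, its $L^2(\mathbb R^2)$ norm is a constant times $\|e^{i\theta}\|_{\dot H^{j-1/2}}$. Moser's inequality gives $\nabla\ell\in H^{k+1}(\mathbb R^2)$. This proves compactness and the first two mapping properties.

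By (2.1), $\mathcal L$ maps $H^1\to H^{k+2}$. Also $[e^{i\theta},H]$ maps $H^1\to H^{k+3/2}$, because its symbol vanishes unless $e^{i\theta}$ carries the largest frequency. Now use (2.1) again. Each step is smooth in $\theta$. ∎

We use the following extension theorem [K]: a bi-Lipschitz embedding $\mathbb R\to\mathbb C$ extends to a bi-Lipschitz homeomorphism of $\mathbb C$, with constants depending only on the original ones. Hence the trace and extension theorems for a half-plane hold in $\Omega_j$, with constants depending only on $\mathrm{CA}$.

**Lemma 2.2.** *Let $\theta\in H^\infty$, $\eta\in L^2$ and $\mathrm{CA}<\infty$.*

*(a) If $\gamma\in H^\infty\cap\dot H^{-1/2}$, then $w\in L^2(\mathbb C)$. For each $j=1,2$,*
$$\|(\gamma,m,U)\|_{\dot H^{-1/2}}\le C(\mathrm{CA})\|w\|_{L^2(\Omega_j)}.$$

*(b) $\operatorname{Im}\mathcal K$ maps $L^2$ into $\partial_sH^\infty$, and $1+A\operatorname{Im}\mathcal K$ is invertible on $L^2$.*

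*Proof.* (a) By the trace theorem, the distribution $\gamma\,ds$ on the curve belongs to $\dot H^{-1}(\mathbb C)$. So there is an $L^2$ function with the same $\bar\partial$-derivative as $w$. It equals $w$ by Liouville's theorem, since $|w|\lesssim\operatorname{dist}(\cdot,z(\mathbb R))^{-1/2}$.

Green's formula gives $\langle U,f\rangle=\pm\int_{\Omega_j}\nabla\phi_j\cdot\nabla f$. The same formula with $\nabla^\perp f$ holds for the tangential velocity. So both traces from $\Omega_j$ are bounded in $\dot H^{-1/2}$ by $C\|w\|_{L^2(\Omega_j)}$. Taking $f=\phi_j$ gives
$$\|w\|^2_{L^2(\Omega_j)}=\pm\langle U,\phi_j\rangle\lesssim\|U\|_{\dot H^{-1/2}}\|w\|_{L^2(\Omega_j)}.$$
The norms of $w$ on the two sides are therefore comparable, which proves (a).

(b) Since $\eta\in H^1$, we have $\operatorname{Im}q\in L^2(\mathbb R^2)$. Hence $\operatorname{Im}\ell\in H^\infty(\mathbb R^2)$, which gives the first claim. A null vector $\gamma$ thus falls under (a), with $\mu=0$. Then
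$$\sum_j\rho_j\|w\|^2_{L^2(\Omega_j)}=\langle U,\rho_1\phi_1-\rho_2\phi_2\rangle=0,$$
so $\gamma=0$. The Fredholm alternative applies. ∎

**Proposition 2.3.** *Every smooth state generates a unique local solution. Along it, $E$ is constant and $Y'=\int\eta U\,ds$.*

*Proof.* We adapt the energy method of [AS] to the line. By Lemma 2.2(b) we may use $(\theta,\gamma)$ as the unknown, in $X^k=H^{k+3/2}\times H^k$ with $k\ge6$. We keep $\theta$ close to its initial value in $H^3$, so that $\mathrm{CA}$ and $(1+A\operatorname{Im}\mathcal K)^{-1}$ stay bounded.

Differentiating and using (2.1),
$$\partial_s(\mathcal C\gamma)=i\kappa\,\mathcal C\gamma+e^{i\theta}\mathcal C(e^{-i\theta}\gamma)_s,$$
$$\partial_t(\mathcal C\gamma)=\mathcal C\gamma_t+i[\theta_t,\mathcal C]\gamma+[z_t,\mathcal C](e^{-i\theta}\gamma)_s.$$
By Lemma 2.1, it follows that
$$\theta_t=|D|\gamma+(V-m)\theta_s \pmod{H^{k+3/2}},$$
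$$m_t=(\operatorname{Im}\mathcal K)\gamma_t+U|D|\gamma+\gamma\gamma_s \pmod{H^k}.$$
The equation $\gamma_t=\mu_t-Am_t$ determines $\gamma_t\in L^2$, and then $(\operatorname{Im}\mathcal K)\gamma_t\in H^k$.

Let $\langle D\rangle$ be a smooth positive even multiplier equal to $|D|$ for $|\xi|\ge1$. In terms of paraproducts, the system becomes
$$\begin{aligned}\theta_t&=|D|\gamma+T_{a_1}\langle D\rangle^{-1}\gamma+T_{V-m}\theta_s+R_1,\\ \gamma_t&=-\theta_{ssss}+T_{a_2}\theta_{ss}+T_{V-m-2A\gamma}\gamma_s+R_2.\end{aligned}$$
Here $a_1=-\kappa^2$ comes from $T_\kappa V$, and $a_2=\tau-\frac32\kappa^2$. The map $R=(R_1,R_2):X^k\to X^k$ is Lipschitz on bounded sets and commutes with translations. Difference quotients therefore show that, on bounded sets of $X^k$, its $X^{k+1}$ norm grows at most linearly in the $X^{k+1}$ norm of the unknown.

Put $p=\langle D\rangle^{k+3/2}\theta$ and $r=\langle D\rangle^k\gamma$. For large $C$, consider the coercive energy
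$$\|p\|_2^2+\|r\|_2^2+\int(a_2-a_1)(\langle D\rangle^{-1}p)^2+C\|\langle D\rangle^{-2}p\|_2^2.$$
In its time derivative the terms of order $5/2$ cancel. The transport terms are skew-adjoint up to bounded operators. The remaining unbounded term, $2\int(a_1-a_2)\,r\,\langle D\rangle^{1/2}p$, is cancelled by the derivative of the third summand.

This estimate is uniform for the Galerkin approximations with sharp Fourier cutoffs. It gives bounds in $X^6$ on some interval, and then inductively in every $X^k$ on the same interval. Applied to differences, it gives convergence and uniqueness. The conditions on $\eta$ and $\mu$ persist, because $\eta_t=V\sin\theta+U\cos\theta\in H^\infty$ and $\mu_t\in\partial_sH^\infty$.

For the energy, note that $\operatorname{Im}\ell\in C^1_tH^\infty(\mathbb R^2)$, so $\gamma_t\in\partial_sH^\infty$. The function $w_t$ is the Cauchy integral of $\gamma_t-(\gamma(V+iU))_s$, and so lies in $L^2(\mathbb C)$. The transport theorem, Green's formula and Bernoulli's law show that the kinetic energy has derivative $-\int(p_1-p_2+g\eta)U\,ds$. Integration by parts gives
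$$\frac d{dt}\int\frac{\kappa^2}2=\int(\kappa_{ss}+\tfrac12\kappa^3)U,\qquad \frac d{dt}\int(1-\cos\theta)=-\int\kappa U,\qquad Y'=\int\eta U.$$
Hence $E'=0$. ∎

## 3. Reduction to a unit-time estimate

**Lemma 3.1.** *If $T<\infty$ and $\mathrm{CA}\le C_*$ on $[0,T)$, then $\|\theta\|_{H^1}+\|(\gamma,m,U)\|_{\dot H^{-1/2}}$ is bounded on $[0,T)$.*

*Proof.* By the divergence theorem, $Y=\int_{\Omega_1}(\operatorname{Im}\zeta)_++\int_{\Omega_2}(\operatorname{Im}\zeta)_-$. The $W^{1,1}$ trace inequality, applied to $(\operatorname{Im}\zeta)_\pm^2$, gives $\|\eta\|_2^2\lesssim Y$. Also $\|\eta_s\|_2^2\le\|\eta\|_2\|\kappa\|_2$.

Let $O$ be the set where the uncentered maximal function of $\eta_s$ exceeds $1/(2C_*)$. Then $|O|\lesssim\|\eta_s\|_2^2$. If $s\notin O$, then $|\operatorname{Im}q(s,s')|\le1/(2C_*)$ for all $s'$, so $\operatorname{Re}q(s,s')$ never vanishes. Since $\ell\to0$ at infinity, this forces $|\theta(s)|<\pi/2$, and so $|\theta(s)|\lesssim|\eta_s(s)|$. Therefore
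$$\int(1-\cos\theta)\lesssim\|\eta_s\|_2^2,\qquad \|\theta\|_\infty\le\frac\pi2+|O|^{1/2}\|\kappa\|_2,\qquad \|\theta\|_2\lesssim(1+\|\theta\|_\infty)\|\eta_s\|_2.$$

Let $e$ be the kinetic energy plus $\|\kappa\|_2^2+Y$. Conservation of $E$ and Young's inequality give $e\lesssim|E|+Y$. By Lemma 2.2, $|Y'|\le\|\eta\|_{\dot H^{1/2}}\|U\|_{\dot H^{-1/2}}\lesssim e$. Gronwall's lemma finishes the proof. ∎

From now on $N,M,L,K$ range over $1,2,4,\dots$. We use Littlewood–Paley projections $P_N$ with smooth even symbols. The symbol of $P_1$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $N\ge2$, the symbol of $P_N$ is supported in $N/2\le|\xi|\le2N$. Put
$$\mathcal B_k(t)=\sup_{N\ge2}N^{k+1/2}\big(\|P_N\kappa\|_2+N^{-1/2}\|P_N\mu\|_2\big).$$

**Proposition 3.2.** *Given an integer $k\ge1$ and $C_*\ge1$, there is $C$ such that the following holds for all sufficiently small $\varepsilon_0>0$. Suppose that $|\tau|+|g|\le\varepsilon_0^2$, and that a solution on $[0,T]$, $T\le1$, satisfies*
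$$\mathrm{CA}\le C_*,\qquad \|\kappa\|_2+\|(\gamma,m,U)\|_{H^{-1/2}}\le\varepsilon_0,\qquad \|\theta\|_2\le C_*/\varepsilon_0.\tag{3.1}$$
*Then $\mathcal B_k(t)\le C(1+\mathcal B_k(0))$ on $[0,T]$.*

**Proof of Theorem 1.** Suppose that $T^*<\infty$ and that $\mathrm{CA}$ is bounded. Apply the scaling
$$(\theta,\mu)\mapsto(\theta,\lambda^{-3/2}\mu)(t/\lambda^{5/2},s/\lambda).$$
It preserves $\mathrm{CA}$ and replaces $(\tau,g)$ by $(\lambda^{-2}\tau,\lambda^{-4}g)$. It multiplies $\|\kappa\|_2$ and the $\dot H^{-1/2}$ norms by $\lambda^{-1/2}$, and $\|\theta\|_2$ by $\lambda^{1/2}$. By Lemma 3.1, for large $\lambda$ the hypotheses of Proposition 3.2 hold on the whole rescaled interval, with $\varepsilon_0$ a fixed multiple of $\lambda^{-1/2}$ and $C_*$ independent of $\lambda$.

For each $k$, choose $\lambda$ large and apply the proposition finitely many times. This bounds $\theta$ and $\mu$ in every $H^k$ on $[0,T^*)$. Lemma 2.1 and the identity $\gamma=\mu-A(\operatorname{Im}\mathcal K)\gamma$ then bound $\gamma,m,U$. By (1.1), the solution converges to a smooth state as $t\uparrow T^*$. Proposition 2.3 extends it, a contradiction. ∎

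**Proof of Theorem 2.** In both cases every term of $E$ is nonnegative.

(a) We have $\frac\sigma2\kappa^2+\tau(1-\cos\theta)\ge2\sqrt{\sigma\tau}\,|\theta_s\sin(\theta/2)|$. Let $a=\min(\pi,\sup\theta)$ and $b=\min(\pi,-\inf\theta)$. Since $\theta$ vanishes at both ends,
$$E\ge8\sqrt{\sigma\tau}\Big(2-\cos\frac a2-\cos\frac b2\Big)\ge16\sqrt{\sigma\tau}\Big(1-\cos\frac{a+b}4\Big).$$
So the oscillation of $\theta$ stays below a constant less than $\pi$. This bounds $|q|$ from below.

(b) While $|\theta|<\pi/2$, we have $\|\sin\theta\|_2^2=-\int\eta\kappa\cos\theta\le(2Y)^{1/2}\|\kappa\|_2$. Hence
$$2(1-\cos\|\theta\|_\infty)\le\|\sin\theta\|_2\|\kappa\|_2\le(2Y)^{1/4}\|\kappa\|_2^{3/2}\le\frac E2\Big(\frac{27}{g\sigma^3}\Big)^{1/4}<2.$$
By continuity, $\|\theta\|_\infty$ stays below a constant less than $\pi/2$.

In both cases $\mathrm{CA}$ and the norms in Lemma 3.1 are bounded uniformly in time. Theorem 1 gives $T^*=\infty$. For each $k$ a single $\lambda$ works for all time, so iteration gives the exponential bound. Negative times follow from the symmetry $(t,\mu)\mapsto(-t,-\mu)$. ∎

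The rest of the paper proves Proposition 3.2.

## 4. The bootstrap

Put $\varepsilon=\varepsilon_0^{1/20}$. Define $\Lambda\ge1$ by $\varepsilon\Lambda^{k+1/2}=\varepsilon+\mathcal B_k(0)$, and set
$$c_N=\varepsilon\min\big(1,(\Lambda/N)^{k+1/2}\big).$$
Mixed norms $L^pL^r$ are taken over $[0,T]\times\mathbb R$. We write
$$f^y(s)=f(s+y),\qquad \langle y\rangle=1+|y|,\qquad \langle y\rangle_N=1+|y|^{1/2}N^{-1/4}.$$
For vectors $y$ we use the maximum norm. Note that (3.1) gives $\|\theta\|_\infty\lesssim1$.

**Waves.** Split each $P_N$, $N\ge2$, in a scale-invariant way into a fixed number of multipliers $P_I$. Each has a smooth real symbol supported in an interval $I$ of length $N/1000$, called a *bin of frequency $N$*. Throughout, $I$ has frequency $N$. Two bins of frequencies $N,M$ are *close* if their distance is at most $\max(N,M)/1000$.

On $|\xi|\ge1/2$ define
$$\omega(\xi)=(|\xi|^5+\tau|\xi|^3)^{1/2},\qquad \mathcal J=\omega(D)^{-1}|D|^2H,\qquad u=\kappa-i\mathcal J\mu,\qquad u_I=P_Iu.$$
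The multiplier $\mathcal J$ has order $-1/2$. By (1.1),
$$(\partial_t+i\omega(D))u_I=P_I\Big\{(U-H\mu)_{ss}+(V\kappa)_s-i\mathcal J\big(V\mu+W-\tfrac12\kappa^3\big)_s+ig\mathcal J\sin\theta\Big\}.\tag{4.1}$$

We call $u_I$ and $\bar u_I$ *waves* with bin $I$. We call $P_1\kappa$, $P_1\mu$ and $HP_1\mu$ *low inputs*, of frequency $1$. Waves and low inputs, together with the far inputs of Section 5, are the *inputs*. Two inputs are *close* if they are waves with close bins. Otherwise they are *separated*.

**Bootstrap assumptions.** For waves or low inputs $f,f'$ of frequencies $N\ge M$, and all $y$, assume
$$\|f\|_{L^\infty L^2}\le C_0c_N,\tag{B1}$$
$$\|f\,f'^{\,y}\|_{L^2L^2}\le C_0^2N^{-3/4}\langle y\rangle_N\,c_Nc_M\quad\text{if $f,f'$ are separated},\tag{B2}$$
$$\|\partial_s(u_I\bar u_J^{\,y})\|_{L^2L^2}\le C_0^2N^{1/4}\langle y\rangle\,c_Nc_M\quad\text{if $I,J$ are close}.\tag{B3}$$
We also assume (B2) for a wave $f$ and $f'=P_1\theta$, with $c_M$ replaced by $1/\varepsilon_0$.

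The least valid $C_0$ is continuous in $T$, because the solution is in $C_tH^\infty$. It is $O(1)$ as $T\to0$. So it suffices to recover these bounds with a constant independent of $C_0$, for $\varepsilon$ small depending on $C_0$. Then (B1) gives Proposition 3.2. Implicit constants may now depend on $k$, $C_*$ and $C_0$.

Apply the inequality $\|\rho\|_\infty\lesssim\|\rho\|_1^{1/3}\|\rho_s\|_2^{2/3}$ to $\rho=|u_I|^2$. With Bernstein's inequality, this gives
$$\|f\|_{L^\infty L^\infty}\lesssim N^{1/2}c_N,\qquad \|f\|_{L^6L^\infty}\lesssim N^{1/12}c_N.\tag{4.2}$$

**Multilinear operators.** We use operators of the form
$$Z(f_1,\dots,f_n)=\int f_1^{y_1}\cdots f_n^{y_n}\,d\nu(y),\qquad \|Z\|=\int\langle y\rangle^2\,d|\nu|.$$
When the inputs or the output are frequency localized, we insert smooth cutoffs in the symbol before taking this norm. The norm is submultiplicative under products and compositions. A symbol that is smooth at the scales of its dyadic support has norm bounded by its size. By Minkowski's inequality, we may estimate $Z$ as $\|Z\|$ times a product of translates.

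## 5. The far field

Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\theta^\sharp=(1-P_1)\theta$ and $H^\sharp=H(1-P_1)$. Let $H_\chi$ be convolution with $\chi(h)/(\pi h)$. Then $S=H^\sharp-H_\chi$ has a Schwartz symbol. Define
$$\mathcal Tf=\frac1\pi\int\chi(h)\Big(\frac{e^{i\theta(s)}}{q(s,s-h)}-1\Big)f(s-h)\frac{dh}h+(e^{i\theta^\sharp}-1)Sf,$$
$$F_0=\frac1\pi\int(1-\chi(h))\Big(\frac{e^{iP_1\theta(s)}}{q(s,s-h)}-1\Big)\gamma(s-h)\frac{dh}h.$$
Splitting the kernel of $\mathcal C$ gives the exact formula
$$U+im=H^\sharp\gamma+\mathcal T\gamma+e^{i\theta^\sharp}G,\qquad G=HP_1\mu+F,\qquad F=F_0-AHP_1m.\tag{5.1}$$
The imaginary part of $\mathcal C(U+im)=-\gamma$ removes the Hilbert transform from $F$:
$$F=F_0+AP_1\big((\operatorname{Re}\mathcal K)m+(\operatorname{Im}\mathcal K)U\big).\tag{5.2}$$

**Lemma 5.1.** *We have*
$$\|P_LF\|_{L^\infty L^2}\lesssim\varepsilon L^{-2}c_L,\tag{5.3}$$
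$$\|F^yu_I\|_{L^2L^2}+\|F_s^yu_I\|_{L^2L^2}\lesssim\varepsilon N^{-3/4}\langle y\rangle^{1/2}c_N.\tag{5.4}$$
*If $I,J$ are separated bins of comparable frequencies, then*
$$\|F^yu_J^{y'}u_I\|_{L^1L^1}\lesssim\varepsilon N^{-9/8}\langle(y,y')\rangle\,c_N^2.\tag{5.5}$$

*Proof.* Let $f$ be the sum of the absolute values of $(1-\partial_s)^{-1}$ applied to $\gamma$, $m$ and $U$. Then $\|f\|_{L^2\cap L^{12}}\lesssim\varepsilon_0$. Put
$$d(s,h)=|\theta(s)-\theta(s-h)|+\int_0^1|\theta(s)-\theta(s-\lambda h)|\,d\lambda+\mathbf 1_{|h|\ge1}\big(|\theta^\sharp(s)|+|P_1\kappa(s)|\big),$$
$$\Phi(s)=\int d(s,h)f(s-h)\frac{dh}{|h|}.$$
With $h=s-s'$, we have $\partial_sq=(e^{i\theta(s)}-q)/h$ and $\partial_{s'}q=(q-e^{i\theta(s')})/h$. So $|\nabla\ell|\lesssim d/|h|$. Integrate by parts once in $F_0$, and use $\mathcal K\partial_s=\partial_s\mathcal L$ in (5.2). This gives
$$|F|+|F_s|\lesssim\Phi+\langle\cdot\rangle^{-10}*\Phi.$$
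It suffices to prove (5.4) and (5.5) for $\Phi$.

For $R\in2^{\mathbb Z}$, let $d_R(s)$ and $f_R(s)$ be the root mean squares of $d(s,h)$ and $f(s-h)$ over $R\le|h|<2R$. Then $\Phi\lesssim\sum_Rd_Rf_R$. At each time, $\|d_R\|_\infty\lesssim1$ and $\|d_R\|_2\lesssim\min(\varepsilon_0R,1/\varepsilon_0)$.

*Scales $R<1$.* Here $\|f_R\|_\infty\lesssim\varepsilon_0R^{-1/12}$ and $\|f_R\|_4\lesssim\varepsilon_0$. The map $P_K\kappa\mapsto P_K\theta-(P_K\theta)^{-h}$ has norm $\lesssim\min(|h|,1/K)$. Use (B2) on the pieces of $\kappa$ separated from $u_I$. On close pieces use (4.2) and $\min(R,1/N)N^{1/12}\le R^{1/6}N^{-3/4}$. We get
$$\|d_R^yu_I\|_{L^2L^2}\lesssim\varepsilon R^{1/6}N^{-3/4}\langle y\rangle^{1/2}c_N.$$

*Scales $R\ge1$.* Here $\|f_R\|_\infty\lesssim\varepsilon_0R^{-1/2}$ and $\|f_R\|_4\lesssim\varepsilon_0R^{-1/4}$. Treat $\theta^\sharp$ as above. For differences of $P_1\theta$, use (B2) either for $P_1\kappa$ or for $P_1\theta$. Since $\min(\varepsilon_0R,1)\le\varepsilon R^{1/20}$, we get
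$$\varepsilon_0\|d_R^yu_I\|_{L^2L^2}\lesssim\varepsilon R^{1/20}N^{-3/4}(1+R^{1/2}N^{-1/4})\langle y\rangle^{1/2}c_N.$$

To obtain (5.4), put $f_R$ in $L^\infty$ and sum. Use the displayed bounds for $R\le N^2$, and $\|d_R\|_\infty\lesssim1$ for $R>N^2$.

For (5.5), we suppress translations. By Cauchy–Schwarz,
$$\|d_Rf_Ru_Ju_I\|_{L^1L^1}\le\big(\|d_Ru_I\|_{L^2L^2}\|d_Ru_J\|_{L^2L^2}\|u_Iu_J\|_{L^2L^2}\big)^{1/2}\|f_R\|_{L^\infty L^4}.$$
This suffices for $R<1$. For $R\ge1$ it gives $\varepsilon R^{-1/5}(1+R^{1/2}N^{-1/4})N^{-9/8}c_N^2$, which we use for $R\le N^{5/6}$. For larger $R$, put $d_Rf_R$ in $L^\infty L^2$ to get $\varepsilon R^{-9/20}N^{-3/4}c_N^2$. Both sums are $O(\varepsilon N^{-9/8}c_N^2)$.

Finally, $\|F\|_2\lesssim\sum_R\|d_R\|_2\|f_R\|_\infty\lesssim\varepsilon_0$. This proves (5.3) for $L\lesssim1$. For large $L$ only $F_0$ contributes. Differentiate its integrated-by-parts form twice:
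$$\partial_s^2F_0=\kappa a_1+a_2.$$
Each $a_j$ is a finite sum of products of two factors. One is a polynomial in $e^{i\theta}$, $e^{iP_1\theta}$ and derivatives of $P_1\theta$. The other is an integral of $(1-\partial_s)^{-1}\gamma$ against a smooth function of $(h,z(s)-z(s'))$ times a bounded function of $s'$. These kernels are supported in $|h|\ge1$ and are $O(|h|^{-1})$, and their derivatives in $(h,z(s)-z(s'))$ are $O(h^{-2})$. Each product has either an $O(h^{-2})$ kernel or a derivative of $P_1\theta$.

The chain rule and the Gagliardo–Nirenberg inequalities therefore give
$$\|a_j\|_{H^1}\lesssim\varepsilon_0,\qquad \|a_j\|_{H^{k+1}}\lesssim\varepsilon_0(1+\|\kappa\|_{H^k})\lesssim\varepsilon_0\Lambda^k.$$
Thus $\|P_La_j\|_2\lesssim\varepsilon L^{-1/2}c_L$, and
$$\|P_L(\kappa a_1)\|_2\lesssim\|P_{\gtrsim L}\kappa\|_2\|a_1\|_\infty+\|P_{\ll L}\kappa\|_\infty\|P_{\sim L}a_1\|_2\lesssim\varepsilon c_L.\qquad∎$$

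The real and imaginary parts of $LP_LF$ are the *far inputs* of frequency $L$. By (5.3) they satisfy (B1) and (4.2) with an extra factor $L^{-1}$. They also satisfy (B2), with weight $\langle y\rangle^{1/2}$, when paired with any input. If the partner is a wave of much higher frequency, this follows from (5.4), with $c_L$ replaced by $\varepsilon$. Otherwise it follows from (5.3) and (4.2).

The replacement of $c_L$ by $\varepsilon$ is harmless. Below we use the decay of $c_L$ only on the input of highest frequency and on the test function $u_I$.

## 6. Multilinear expansion

Write $X\preceq X'$ for $X\le C^nX'\prod_jL_j^{\delta}$. Here $n$ is the degree of the term, $\delta=10^{-3}$, and the product runs over all input and output frequencies. This notation absorbs logarithms and powers of $n$.

Expand $\mathcal Tf=\sum_{n\ge1}\mathcal T_n(\kappa,\dots,\kappa;f)$ in homogeneous terms.

**Lemma 6.1.** *Let the curvature inputs have frequencies $K_1\ge\dots\ge K_n$.*

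*(a) $\|\mathcal T_n\|\preceq\prod_jK_j^{-1}$. If $f$ or the output has frequency $L$, this improves by the factor $\min(1,K_1/L)^3$.*

*(b) If $n\ge2$ and $f$ has frequency $L$, then $\|\mathcal T_n\|\preceq\min(1,K_2/L)\prod_jK_j^{-1}$.*

*(c) If $n=2$ and all inputs have frequency $\sim N$, then $\int|y|\langle y\rangle\,d|\nu|\lesssim N^{-3}\log(2N)$.*

*Proof.* The term containing $S$ is immediate. For the integral, write $e^{i\theta(s)}/q=1/p$, where
$$p=\int_0^1e^{i(\theta(s-\lambda h)-\theta(s))}d\lambda.$$
Expand $1/p-1=\sum_{r\ge1}(1-p)^r$ and then the exponential. Let $a_j(h)$ be the integral of the $j$-th curvature input over $[s-h,s]$. The terms of degree $n$ are products of averages $\int_0^1\prod_ja_j(\lambda h)\,d\lambda$ over groups of indices. Their coefficients have total size at most $C^n$.

As operators on the inputs, for $|h|\le2$,
$$\|a_j(\lambda h)\|\lesssim\min(|h|,K_j^{-1}),\qquad \|\partial_h^la_j(\lambda h)\|\lesssim K_j^{l-1},\qquad \Big\|\partial_h^l\frac{a_n(\lambda h)}h\Big\|\lesssim\frac{K_n^l}{1+K_n|h|}.$$
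Integration in $h$ gives the first bound. A derivative of $f(s-h)$ can be moved to the other factors by integrating by parts in $h$, at a cost $O(nK_1)$. This proves (a), both for $f$ and for the output.

For any function $b$,
$$\partial_h\int_0^1b(\lambda h)\,d\lambda=\frac1h\Big(b(h)-\int_0^1b(\lambda h)\,d\lambda\Big).$$
So one integration by parts costs only $O(n/|h|)$, and
$$\|\mathcal T_n\|\le C^nL^{-1}\int_{|h|\le2}h^{-2}\prod_j\min(|h|,K_j^{-1})\,dh.$$
This gives (b). For (c), insert the factor $|h|+1/N$ in the last integral. ∎

The first term is explicit. Let $\alpha$ be the even function with $\alpha''=\hat\chi/\pi$ such that $\alpha(\xi)-|\xi|$ decays rapidly. Then $H_\chi$ has symbol $-i\alpha'$. We have $\mathcal T_1=i\mathcal M$, where $\mathcal M(\kappa,f)-\theta^\sharp Sf$ has symbol
$$\int_0^1(1-\lambda)\alpha''(\xi'+\lambda\xi)\,d\lambda=\frac{\alpha(\xi+\xi')-\alpha(\xi')-\xi\alpha'(\xi')}{\xi^2}.$$
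Let $\kappa$, $f$ and the output have frequencies $K,L,N$. The symbol of $\mathcal M$ is real and smooth at these scales. From the formula,
$$\|\mathcal M\|\lesssim NK^{-2}\ \text{ if }L\lesssim K,\qquad \|\mathcal M\|\lesssim L^{-10}\ \text{ if }L\gg K,\tag{6.1}$$
$$\mathcal M(\kappa,f)=\theta H^\sharp f-fH\theta+\big(\text{an operator of norm }O(LK^{-2})\big)\ \text{ if }L\ll K.\tag{6.2}$$

By (5.1),
$$\gamma=\sum_{r\ge0}(-A\operatorname{Im}\mathcal T)^r\big(\mu-A\operatorname{Im}(e^{i\theta^\sharp}G)\big).$$
Substituting in (5.1) expands $m$ and $U$ as well. We decompose $\kappa$, $\mu$ and $G$ into inputs. By Lemma 6.1(a) and Bernstein's inequality, the resulting series converge absolutely in $L^2$ at each time. The terms of degrees one and two are
$$\begin{gathered}\gamma_{(1)}=\mu-A\operatorname{Im}F,\qquad m_{(1)}=\operatorname{Im}F,\qquad U_{(1)}=H^\sharp\gamma_{(1)}+\operatorname{Re}G,\\ m_{(2)}=\mathcal M(\kappa,\gamma_{(1)})+\theta^\sharp\operatorname{Re}G,\qquad \gamma_{(2)}=-Am_{(2)},\qquad U_{(2)}=-AH^\sharp m_{(2)}-\theta^\sharp\operatorname{Im}F.\end{gathered}\tag{6.3}$$

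Each term $Z$ of $\gamma$, $m$ or $U$ has curvature inputs of frequencies $K_1\ge K_2\ge\cdots$ and one *velocity input* of frequency $L$, which comes from $\mu$ or $G$. Let $[Z]$ be $\|Z\|$ times the product of all input frequencies. Put $\tilde L=1$ if the velocity input comes from $G$. Otherwise put $\tilde L=\min(L,K_1)$, or $\tilde L=L$ if there is no curvature input. Lemma 6.1(a) gives
$$[Z]\preceq\tilde L^{3/2}.\tag{6.4}$$
If there are at least two curvature inputs and the output has frequency $N$, then
$$[Z]\preceq\tilde L^{3/2}\min(1,K_2/P)^{1/2},\qquad P=\min(N,\tilde L).\tag{6.5}$$
For a velocity input from $G$, this is (6.4). For a single $\mathcal T_n$ applied to $\mu$, take the geometric mean of (a) and (b). For a longer chain, apply (a) to the input of the innermost operator and to the output of the outermost. One of these two operators has all its curvature frequencies at most $K_2$.

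**Splitting $V$.** Expand $V_s=\kappa U$. Let $Q_{M,K}$ be the part of $P_M(\kappa U)$ whose largest input frequency is $K$. Put
$$Q_1=P_1(\kappa U),\quad V_1=P_1V;\qquad Q_M=\sum_{K\ge2^{10}M}Q_{M,K},\quad V_M=\partial_s^{-1}Q_M\quad(M\ge2).$$
The remainder $V^b=V-\sum_{M\ge1}V_M$ consists of terms whose inputs have frequency $\lesssim M$, where $M$ is the frequency of the term itself.

**Admissible terms.** Consider a term with $n\ge3$ inputs and output frequency $N$. List all $n+1$ frequencies as $L_1\ge L_2\ge\cdots$. Necessarily $L_2\ge L_1/(4n)$. Call the term *admissible* if
$$\|Z\|\preceq NL_4^{-1/2}\prod_{j\ge5}L_j^{-1},\qquad\text{equivalently}\qquad [Z]\preceq L_1L_2L_3L_4^{1/2}.$$
Call it *parallel* if $n=3$, all inputs are waves, and their bins and the output bin are mutually close.

**Lemma 6.2.** *All terms of degree at least three in $U_{ss}$, $\mathcal JW_s$, $\mathcal J(\kappa^3)_s$, $(V^b\kappa)_s$ and $\mathcal J(V^b\mu)_s$ are admissible.*

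*Proof.* For $U_{ss}$, (6.5) gives $[Z]\preceq L_1^2P\min(P,K_2)^{1/2}$. Here $P\le L_3$ and $\min(P,K_2)\le L_4$.

For $W$, let $L,L'$ be the two velocity frequencies, and put $P=\min(\tilde L,\tilde L')$. By (6.4),
$$[Z]\preceq N^{1/2}(\tilde L\tilde L')^{3/2}\le L_1^{3/2}P(NP)^{1/2}.$$
Both velocity inputs and some curvature input have frequency at least $P$. So $P\le L_3$ and $\min(N,P)\le L_4$, which suffices.

For $\kappa^3$, we have $[Z]\lesssim N^{1/2}K_1K_2K_3$.

A term of $V^b$ at frequency $M$ has $[Z]\preceq K_0L^{3/2}/M$. Here $K_0$ is the frequency of the explicit factor $\kappa$, and $K_0,L\lesssim M$. Let $N'$ be the frequency of the factor multiplying $V^b$, so $N'\lesssim\max(N,M)$. For $(V^b\kappa)_s$ we get $[Z]\preceq NN'LK_0^{1/2}$. For $\mathcal J(V^b\mu)_s$ we get the same bound if $N'\lesssim N$, and $N^{1/2}N'K_0L$ if $N'\lesssim M$. ∎

A term $h$ in the equation for $u_I$ is called *moderate* if
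$$\|h\|_{L^{3/2}L^2}\lesssim\varepsilon N^{5/6}c_N.$$
It is *negligible* if, in addition, $\|h\,u_I^y\|_{L^1L^1}\lesssim\varepsilon\langle y\rangle c_N^2$ for all $y$. In particular, a term of size $O(\varepsilon c_N)$ in $L^{3/2}L^2$ is negligible.

**Lemma 6.3.** *The sum of the admissible terms with output in $I$ is moderate. The same bound holds for output frequency $1$. After the parallel terms are removed, the sum is negligible.*

*Proof.* The highest input has frequency at least $N/(4n)$, so it contributes at most $C^nc_N$. Every other input contributes $O(\varepsilon)$. The sum over $n$ therefore converges, and we track only powers of the frequencies.

We use one observation repeatedly. If a wave of frequency $K$ is close to two other waves, then the product of the three has frequency at least $K/4$.

*The moderate bound.* Order the inputs $f_1,f_2,\dots$ by their frequencies $K_1\ge K_2\ge\cdots$, so that $L_j\ge K_j$.

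Suppose $f_1$ is separated from $f_2$ or $f_3$. Then (B2) and (4.2) bound $f_1f_2f_3$ in $L^{3/2}L^2$ by $K_1^{-2/3}$. With the other inputs in $L^\infty L^\infty$, the term is $\preceq NK_1^{-2/3}\prod_{j\ge5}K_j^{-1/2}$.

Otherwise the observation gives $L_4\gtrsim K_1/n$. Put $f_1$ in $L^\infty L^2$ and $f_2,f_3,f_4$ in $L^6L^\infty$. The term is $\preceq NK_1^{-1/4}\prod_{j\ge5}K_j^{-1/2}$. Both bounds sum to $O(N^{5/6})$.

*The tested bound.* Now include $u_I^y$ among the factors $f_j$, ordered by $L_j$. Factors not mentioned go in $L^\infty L^\infty$ and contribute $L_j^{-1/2}$.

1. Suppose $L_4\le L_1/(100n)$. Then $f_4$ is separated from both $f_1$ and $f_2$. By the observation, $f_3$ is separated from at least one of them. Two applications of (B2) give $L_1\cdot L_1^{-3/2}$.

2. Suppose $L_4>L_1/(100n)$ and $n=3$. Unless the term is parallel, some pair is separated. We get $L_1^{1/2-3/4+1/12}=L_1^{-1/6}$.

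3. Suppose $L_4>L_1/(100n)$, $n\ge4$, and $f_5$ is separated from $f_1$. Put $f_1f_5$ and $f_2f_3f_4$ in $L^2L^2$. We get $L_1^{1/2-3/4+1/6}=L_1^{-1/12}$.

4. In the remaining case $L_5\sim L_1$. Put two factors in $L^\infty L^2$ and three in $L^6L^\infty$. We get $L_1^{-1/2+1/4}$.

In each case the gain exceeds the loss $L_1^{5\delta}$, and the frequency sums converge. ∎

**Lemma 6.4.** *For all $M$ and $I$,*
$$\|Q_M\|_{L^2L^2}\lesssim\varepsilon M^{-1/4}c_M,\qquad \|Q_M^yu_I\|_{L^{3/2}L^2}\lesssim\varepsilon N^{-1/6}\langle y\rangle^{1/2}c_N.$$

*Proof.* We claim that each piece occurring in $Q_M$ satisfies
$$\|Q_{M,K}\|_{L^2L^2}\lesssim\varepsilon K^{-1/4}c_K.\tag{6.6}$$
This is clear for $K\lesssim1$, so let $K\ge2^{10}M$.

In the quadratic part both inputs have frequency $\sim K$. Separated pairs contribute $K^{1/2-3/4}$. For close bins, $P_M$ annihilates $u_Ju_{J'}$ and its conjugate. Since
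$$\kappa=\tfrac12(u+\bar u),\qquad H\mu=\tfrac i2\,\omega(D)|D|^{-2}(u-\bar u),$$
the two terms containing $u_J\bar u_{J'}$ have the combined symbol
$$\tfrac i4\big(\omega(\xi)\xi^{-2}-\omega(\xi')\xi'^{-2}\big).$$
This is $\xi-\xi'$ times a smooth symbol of size $K^{-1/2}$. So (B3) gives $K^{-1/4}$.

By (6.4), a nonlinear term of $U$ has norm $\preceq\max(K_1,L)^{-1/2}\prod_{j\ge2}K_j^{-1}$. Here $\max(K_1,L)\gtrsim K/n$. Put the explicit $\kappa$ and the inputs of frequencies $K_1,L$ together in $L^2L^2$, at a cost $K^{1/6}$. The result is $\preceq K^{-1/3}\prod_{j\ge2}K_j^{-1/2}$. This proves (6.6) and the first estimate.

For the second estimate with $K\gtrsim N$, combine (6.6) and (4.2) to get $K^{-1/4}N^{1/12}$. For $K\ll N$, pair $u_I$ with the explicit $\kappa$ and put the term of $U$ in $L^6L^\infty$. The quadratic part gives $N^{-3/4}K^{7/12}$, and the higher terms give less. Both sums over $K$ are $O(N^{-1/6})$. ∎

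## 7. The normal form

Put $D_t=\partial_t-V_1\partial_s$. For a bilinear term, $L_1\ge L_2\ge L_3$ denote its three frequencies, including the output frequency $N$.

**Lemma 7.1.** *We have*
$$(D_t+i\omega(D))u_I=\mathcal N_I+b_N\partial_su_I+(\text{parallel terms})+(\text{negligible terms}).$$
*The function $b_N$ is real, and*
$$N^{1/6}\|b_N^yu_I\|_{L^{3/2}L^2}+\|(\partial_sb_N)^yu_I\|_{L^{3/2}L^2}\lesssim\varepsilon\langle y\rangle^{1/2}c_N.\tag{7.1}$$
*The term $\mathcal N_I$ is a sum of bilinear terms with output in $I$ and smooth symbols of size $NL_3^{1/2}$. Their inputs are either two waves, or a low input and a conjugate wave $\bar u_J$.*

*If $f$ is a low input or $P_1\theta$, then $\|D_tf\|_{L^{3/2}L^2}\lesssim\varepsilon$.*

*Proof.* We examine the terms of (4.1) not covered by Lemmas 6.2 and 6.3.

*Linear terms.* Since $U_{(1)}-H\mu=\operatorname{Re}F-AH^\sharp\operatorname{Im}F$, this contribution is negligible by (5.3). The gravity term is negligible because $|g|\le\varepsilon_0^2$, $\|\partial_s\sin\theta\|_2\le\varepsilon_0$ and $\|\partial_s\sin\theta\|_{H^k}\lesssim\Lambda^k$.

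*The terms $V_M$.* If $M=1$ or $M\ll N$, commute $V_M$ past $P_I\partial_s$ and $P_I\mathcal J\partial_s$. This produces $V_M\partial_su_I$. The commutator is an operator of norm $O(1)$ applied to $Q_M$ and an input of frequency $\sim N$. By Lemma 6.4, the commutators sum to $O(\varepsilon c_N)$ in $L^{3/2}L^2$.

For the other $M$, the whole term is an operator of norm $O(1)$ applied to $Q_M$ and an input of frequency $\lesssim M$. These terms sum to $O(\sum_{M\gtrsim N}\varepsilon M^{-1/4+1/12}c_M)$ in the same norm.

*Quadratic terms.* These come from $U_{(2)}$ and $W$, and are of three kinds.

(i) Both inputs are waves. The terms come from $\partial_s^2H^\sharp\mathcal M(\kappa,\mu)$ and $\mathcal J\partial_s((H^\sharp\mu)^2-\mu^2)$. The first has size $NL_3^{1/2}$ by (6.1). So does the second, since its symbol vanishes for large frequencies of opposite signs. We put both in $\mathcal N_I$.

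(ii) A low or far input has frequency $L\gtrsim N$. If it is low, all frequencies are bounded. If it is far, use (5.3) and put the other input in $L^\infty$. The sum is $O(\varepsilon c_N)$ in $L^\infty L^2$.

(iii) A wave of frequency $\sim N$ meets a low or far input of frequency $\ll N$. If that input is $P_1\kappa$, the term is negligible by (6.1). The other terms involve the slow coefficients
$$m^\flat=\operatorname{Im}P_{\ll N}F,\qquad \gamma^\flat=P_1\mu-Am^\flat,\qquad U^\flat=H^\sharp\gamma^\flat+HP_1\mu+\operatorname{Re}P_{\ll N}F.$$
By (6.2) and (6.3), the leading part of $m_{(2)}$ is $U^\flat\theta-\gamma^\flat H\theta$. Hence the leading contributions to $\kappa_t$ and $\mu_t$ are, respectively,
$$-(A\gamma^\flat+m^\flat)\kappa_s-AU^\flat|D|\kappa,\qquad -(A\gamma^\flat+m^\flat)\mu_s+AU^\flat|D|\mu.$$
In the equation for $u_I$ they give
$$-(A\gamma^\flat+m^\flat)\partial_su_I-AP_I(U^\flat|D|\bar u).$$
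The errors, including commutators with $H$, $\mathcal J$ and $P_I$, have norm $O(1)$ on the inputs. They are negligible by (B2) and (5.4).

In the last displayed term, $\bar u$ consists of waves with bins near $-I$, which are separated from $I$. The part of that term containing $F$ is negligible by (5.4) and (5.5), because $N\cdot N^{-9/8}\log N\lesssim1$. We put the part containing low inputs in $\mathcal N_I$.

Set
$$b_N=\sum_{2\le M\ll N}V_M-A\gamma^\flat-m^\flat,$$
with $b_N=0$ for $N\lesssim1$. Then (7.1) follows from Lemma 6.4, (B2) and (5.4).

*Low inputs.* Apply $P_1$ to (1.1). By (3.1), the terms $P_1U_s$, $P_1\kappa_{sss}$, $\tau P_1\kappa_s$ and $gP_1\sin\theta$ are $O(\varepsilon_0)$ in $L^2$. The other terms are estimated as above with $N=1$. In (i), only bounded frequencies now contribute to $W$. This handles $P_1\theta$, $P_1\kappa$ and $P_1\mu$.

For $HP_1\mu$ there is the additional commutator
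$$[H,V_1]\partial_sP_1\mu=[|D|P_{\le8},V_1]P_1\mu-H(Q_1P_1\mu).$$
The kernel of $|D|P_{\le8}$ is $O(\langle y\rangle^{-2})$, and $|V_1^y-V_1|\le|y|^{1/2}\|Q_1\|_2$. Lemma 6.4 gives the bound. ∎

**Lemma 7.2.** *There is $B_I$, with Fourier support in $I$, such that $v_I=u_I+B_I$ satisfies*
$$(D_t+i\omega(D))v_I=b_N\partial_su_I+\mathcal P_I+(\text{negligible terms}).\tag{7.2}$$
*Here $\mathcal P_I$ is a sum of parallel terms, and the whole right side is moderate. Moreover,*
$$\|B_I\|_{L^\infty L^2}\lesssim\varepsilon N^{-5/12}c_N,\qquad \|B_I\|_{L^3L^2}\lesssim\varepsilon N^{-11/12}c_N.\tag{7.3}$$
*Let $f$ be a wave, a low input, $P_1\theta$ or some $B_J$, of frequency $M$. With $N_*=\max(N,M)$ and the convention of (B2) for $P_1\theta$,*
$$\|B_If^y\|_{L^2L^2}\lesssim\varepsilon N_*^{-3/4}\langle y\rangle_{N_*}c_Nc_M.\tag{7.4}$$

*Proof.* For a term of $\mathcal N_I$, let
$$\Delta=\omega(\xi_1+\xi_2)-\iota_1\omega(\xi_1)-\iota_2\omega(\xi_2).$$
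Here $\iota_j=1$ for $u_J$, $\iota_j=-1$ for $\bar u_J$, and the summand is omitted for a low input. For two waves, the three moduli are $b+c\ge b\ge c$ for some $b,c$, and
$$|\Delta|\ge\omega(b+c)-\omega(b)-\omega(c)\gtrsim b^{3/2}c.$$
For a low input and $\bar u_J$, we have $\Delta\sim N^{5/2}$. In both cases $1/\Delta$ is a smooth symbol of size $L_1^{-3/2}L_3^{-1}$, when the lowest and highest frequencies are used as coordinates.

Multiply each symbol of $\mathcal N_I$ by $i/\Delta$, and let $B_I$ be the sum of the resulting terms $B(f_1,f_2)$. Then
$$\|B\|\lesssim NL_1^{-3/2}L_3^{-1/2}.\tag{7.5}$$
Bernstein's inequality, applied at the lowest of the three frequencies, gives
$$\|B(f_1,f_2)\|_2\lesssim NL_1^{-3/2}\|f_1\|_2\|f_2\|_2.\tag{7.6}$$
This yields the first bound in (7.3), so $B_I$ also obeys (4.2).

We again suppress sizes and translation weights. For inputs of frequencies $K\ge K'$, (4.2) and interpolation with (B2) give
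$$\|f_1f_2\|_{L^3L^2}\lesssim K^{1/12}\ \text{ always},\qquad \|f_1f_2\|_{L^3L^2}\lesssim K^{-1/2}K'^{1/6}\ \text{ if }K\gg K'.\tag{7.7}$$
With (7.5), this gives the second bound in (7.3).

If $M\lesssim N$, then (7.4) follows from (7.3) and (4.2). By symmetry this also covers $f=B_J$. Let $f$ be a wave with $M\gg N$. For terms with $L_1\ll M$, pair $f$ with the higher input of $B$ and put the other in $L^\infty$. This gives $M^{-3/4}NL_1^{-1}L_3^{-1/2}$. For terms with $L_1\gtrsim M$, (4.2) gives $N^{1/2}L_1^{-3/2+1/6}$. Both bounds sum to $O(M^{-3/4})$.

By construction, $(D_t+i\omega(D))B_I$ equals $-\mathcal N_I$ plus terms of three kinds.

*Compositions $B(f,\mathcal N_J)$, or the same with $\overline{\mathcal N_J}$.* Let $f$ and $J$ have frequencies $L$ and $M$. The inner norm is $O(M^{3/2})$. By (7.5), the composition has norm $O(N\min(N,L)^{-1/2})$. So it is admissible, and Lemma 6.3 applies.

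*Terms $B(f,e)$.* Here $e$ is the rest of the equation for the other input, of frequency $M$. By Lemma 7.1, it has size $M^{5/6}$ in $L^{3/2}L^2$. By (7.6), the sum of these terms is moderate. To test it, apply (7.7) to $fu_I^y$. If $L\not\sim N$, we get $NL_1^{-7/6}L_3^{-1/3}$. If $L\sim N$, we get $N^{-5/12}M^{1/3}$ with $M\lesssim N$. Both bounds are summable.

*Commutators of $B$ with $V_1\partial_s$.* These are bounded pointwise by $\|Q_1\|_\infty$ times a superposition of products $|f_1^{y_1}f_2^{y_2}|$, of mass $L_1\|B\|\lesssim NL_1^{-1/2}L_3^{-1/2}$. They are moderate by (4.2) and Lemma 6.4. Among $f_1,f_2,u_I$, the factor of highest frequency is separated from one of the others, since the three frequencies sum to zero. So testing gains $L_1^{-3/4}$, and these terms are negligible. ∎

**Lemma 7.3.** *The symbol of $\mathcal P_I$ is purely imaginary. Its kernel satisfies*
$$\int(N^{-1}+|y|)\langle y\rangle\,d|\nu|\lesssim N^{-1/2+5\delta}.$$

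*Proof.* The multipliers $H$, $\partial_s$ and $\mathcal J$ have imaginary symbols, and $\mathcal M$ has a real symbol. The operator $\mathcal T_2$ preserves real functions, and the substitution $h\mapsto-h$ shows that its symbol is imaginary. So, up to degree three and on wave inputs, $\kappa,\mu,\gamma,m,V^b$ have real symbols and $U$ has imaginary symbols. Hence the corresponding terms of (4.1) have imaginary symbols, and $B$ has real ones. This proves the first claim.

Admissibility gives $\int\langle y\rangle\,d|\nu|\lesssim N^{1/2+5\delta}$. It remains to bound the first moment. The terms from $\kappa^3$ and $V^b$ have symbols of size $N^{1/2}$ that are smooth at scale $N$. The term from $\mathcal T_2$ is covered by Lemma 6.1(c).

Every other term composes two bilinear operators through an intermediate frequency $M\lesssim N$. It is $\mathcal M$ inside $\mathcal M$, or $\mathcal M$ inside $W$, or $\mathcal N_J$ inside $B$. By (6.1) and (7.5), each has size $O(MN^{-1/2})$. Its factors are smooth at scales at least $M$, so its first moment is $O(N^{-1/2})$. The sum over $M$ costs a logarithm. ∎

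## 8. Closing the bootstrap

For $a=(a_1,a_2)$, define
$$\rho_I^a=v_I^{a_1}\bar v_I^{a_2},\qquad j_I^a=b_Nu_I^{a_1}\bar u_I^{a_2}.$$

**Lemma 8.1.** *We have*
$$\partial_t\rho_I^a=-i(\omega(D)v_I)^{a_1}\bar v_I^{a_2}+iv_I^{a_1}(\omega(D)\bar v_I)^{a_2}+\partial_s(V_1\rho_I^a+j_I^a)+\mathcal S,$$
*where $\|\mathcal S\|_{L^1L^1}\lesssim\varepsilon\langle Na\rangle^2c_N^2$.*

*Proof.* The $V_1$ terms give $\partial_s(V_1\rho_I^a)$, up to an error bounded by $\langle Na\rangle\|Q_1\|_{L^1L^\infty}c_N^2$.

Where the right side of (7.2) multiplies $v_I$, we may replace $v_I$ by $u_I$. This follows from moderateness and (7.3), since $5/6<11/12$. The negligible terms then go into $\mathcal S$. The $b_N$ terms give $\partial_sj_I^a$, up to errors containing $\partial_sb_N$, which (7.1) controls.

It remains to treat $\mathcal P_I^{a_1}\bar u_I^{a_2}+u_I^{a_1}\overline{\mathcal P}_I^{a_2}$. By frequency support, each parallel term has exactly one conjugated input. Let $f=\sum_{N/16\le M\le16N}P_Mu$. Then $u_J=P_Jf$ for every bin $J$ close to $I$. So the expression equals
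$$\int f^{y_1}\bar f^{y_2}f^{y_3}\bar f^{y_4}\,d\tilde\nu(y),\qquad \int|y|\langle y\rangle\,d|\tilde\nu|\lesssim N^{-1/2+5\delta}\langle Na\rangle^2.$$
Since the symbol of $\mathcal P_I$ is imaginary, the symbol of this quartic expression vanishes when all four frequencies are equal. Equivalently, the image of $\tilde\nu$ under $y\mapsto y_*=y_1-y_2+y_3-y_4$ is zero. We may therefore subtract $f^{y_*}\bar ff\bar f$ from the integrand.

One passes from $(y_1,y_2,y_3,y_4)$ to $(y_*,0,0,0)$ by translating the pair $(3,4)$, then $(2,3)$, then $(1,2)$. Each step moves one $f$ and one $\bar f$ together by $O(|y|)$. By (B2) and (B3), the derivative of that pair is $O(N^{1/4}\langle y\rangle c_N^2)$ in $L^2L^2$. The other pair is $O(N^{1/12}c_N^2)$ in $L^2L^2$. The total is $O(N^{-1/6+5\delta}\langle Na\rangle^2c_N^4)$. ∎

For a low input $f$, the density $\rho=f^2$ satisfies
$$\partial_t\rho=\partial_s(V_1\rho)+2fD_tf-Q_1f^2.$$
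By (3.1) and Lemma 7.1, the source is $O(\varepsilon c_1^2)$ in $L^1L^1$. The same holds for $P_1\theta$, with $c_1$ replaced by $1/\varepsilon_0$.

Below, $C_1$ denotes constants **independent of $C_0$**.

**Recovering (B1).** Integrate Lemma 8.1 with $a=0$, and use (7.3). For small $\varepsilon$,
$$\|u_I\|_{L^\infty L^2}+\|v_I\|_{L^\infty L^2}\le C_1c_N.$$
For low inputs, (B1) follows from (3.1). So does (B2) for two low inputs.

**The interaction functional.** Let $J$ have frequency $M\le N$. Let $\mathfrak m(\xi_1,\dots,\xi_4)$ be a smooth symbol, cut off to a small neighborhood of $I\times I\times J\times J$. Write
$$\mathfrak m(\xi)=\int e^{i(a_1\xi_1-a_2\xi_2+a_3\xi_3-a_4\xi_4)}\,d\nu(a),$$
and define
$$\mathcal I(t)=\int\!\!\iint_{s<s'}\rho_I^{(a_1,a_2)}(s)\,\rho_J^{(a_3,a_4)}(s'+y)\,ds\,ds'\,d\nu(a).$$

Let $\omega[\xi,\xi']$ denote the divided difference of $\omega$. The linear terms in Lemma 8.1 equal $-\partial_s$ of the density whose symbol has been multiplied by $\omega[\xi_1,\xi_2]$. So their contribution to $\mathcal I'$ is the quartic form in $(v_I,\bar v_I,v_J^y,\bar v_J^y)$ with symbol
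$$\big(\omega[\xi_3,\xi_4]-\omega[\xi_1,\xi_2]\big)\mathfrak m\qquad\text{on }\ \xi_1-\xi_2+\xi_3-\xi_4=0.$$

*Separated bins.* Take $\mathfrak m=(\omega[\xi_3,\xi_4]-\omega[\xi_1,\xi_2])^{-1}$. It has size $\beta=N^{-3/2}$, and the form equals $\|v_Iv_J^y\|_2^2$. The same construction applies with a low input or $P_1\theta$ in place of $v_J$. In that case omit $\omega[\xi_3,\xi_4]$ and take $a_3=a_4=0$.

*Close bins.* On the hyperplane we have $\xi_1-\xi_4=\xi_2-\xi_3$. Hence
$$\omega[\xi_1,\xi_2]-\omega[\xi_3,\xi_4]=(\xi_1-\xi_4)\Theta,$$
where $\Theta\sim N^{1/2}$ is a smooth average of $\omega''$. Take $\mathfrak m=-(\xi_1-\xi_4)/\Theta$. It has size $\beta=N^{1/2}$, and the form equals $\|\partial_s(v_I\bar v_J^y)\|_2^2$.

In both cases $\nu$ has mass at most $C_1\beta$ and decays rapidly in $(Na_1,Na_2,Ma_3,Ma_4)$. This absorbs all weights in $a$, which we now suppress. We have $|\mathcal I|\le C_1\beta c_N^2c_M^2$. After integration in time, the sources $\mathcal S$ contribute $O(\varepsilon\beta c_N^2c_M^2)$. The fluxes contribute $O(\beta)$ times
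$$\iint\Big(|j_I\rho_J^y|+|\rho_Ij_J^y|+|V_1^y-V_1|\,|\rho_I\rho_J^y|\Big)\,ds\,dt.$$
We bound these three terms, omitting the common factor $c_N^2c_M^2$.

By (7.1) and (4.2), the first is at most
$$\|j_I\|_{L^{3/2}L^1}\|\rho_J\|_{L^3L^\infty}\lesssim\varepsilon N^{-1/6}M^{1/6}.$$

The second is the same if $M\sim N$. If $M\ll N$, interpolation using (B2) and (7.4) gives $\|v_Iu_J^y\|_{L^6L^2}\lesssim N^{-1/4}M^{1/3}\langle y\rangle_N$. So the second term is at most
$$\|b_Mu_J\|_{L^{3/2}L^2}\|v_I\|_{L^6L^\infty}\|v_Iu_J^y\|_{L^6L^2}\lesssim\varepsilon(M/N)^{1/6}\langle y\rangle_N.$$

In the separated case, the third term is at most
$$|y|^{1/2}\|Q_1\|_{L^2L^2}\|v_Iv_J^y\|_{L^2L^2}\|v_Iv_J^y\|_{L^\infty L^2}\lesssim\varepsilon|y|^{1/2}N^{-3/4}\langle y\rangle_NM^{1/2}\le\varepsilon\langle y\rangle_N^2.$$
In the close case, write $V_1^y-V_1=\int_0^yQ_1^{y'}dy'$. By Lemma 6.4 and (7.3), $Q_1^{y'}v_I$ has size $\varepsilon N^{-1/6}\langle y\rangle^{1/2}$ in $L^{3/2}L^2$. The other three factors have size $N^{1/6}$ in $L^3L^2$. So the third term is $O(\varepsilon\langle y\rangle^{3/2})$.

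Integrating $\mathcal I'$ over $[0,T]$ now gives, in the separated and close cases respectively,
$$\|v_Iv_J^y\|_{L^2L^2}^2\le(C_1+C(C_0)\varepsilon)\,N^{-3/2}\langle y\rangle_N^2\,c_N^2c_M^2,$$
$$\|\partial_s(v_I\bar v_J^y)\|_{L^2L^2}^2\le(C_1+C(C_0)\varepsilon)\,N^{1/2}\langle y\rangle^2\,c_N^2c_M^2.$$
By (7.4) and Bernstein's inequality, the same bounds hold with $u$ in place of $v$.

Choose $C_0$ large compared with $C_1$, and then $\varepsilon$ small. This improves (B1)–(B3) and closes the bootstrap. Proposition 3.2 follows, and with it Theorems 1 and 2. ∎

## References

[AKT] T. Alazard, I. Kukavica, A. Tuffaha, *Global-in-time weak solutions for an inviscid free surface fluid-structure problem without damping*, arXiv:2404.09820.

[ASY] T. Alazard, C. Shao, H. Yang, *Global well-posedness of a 2D fluid-structure interaction problem with free surface*, arXiv:2504.00213.

[AS] D. M. Ambrose, M. Siegel, *Well-posedness of two-dimensional hydroelastic waves*, Proc. Roy. Soc. Edinburgh Sect. A 147 (2017).

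[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

[HLS] T. Y. Hou, J. S. Lowengrub, M. J. Shelley, *Removing the stiffness from interfacial flows with surface tension*, J. Comput. Phys. 114 (1994).

[IT1] M. Ifrim, D. Tataru, *Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schrödinger flow*, arXiv:2306.00570.

[IT2] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations*, arXiv:2410.10052.

[K] L. V. Kovalev, *Sharp distortion growth for bilipschitz extension of planar maps*, Conform. Geom. Dyn. 16 (2012), 124–131.

[LA1] S. Liu, D. M. Ambrose, *Well-posedness of two-dimensional hydroelastic waves with mass*, J. Differential Equations 262 (2017).

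[LA2] S. Liu, D. M. Ambrose, *Asymptotics of two-dimensional hydroelastic waves: the zero mass, zero bending limit*, arXiv:2406.13288.

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[PT] P. I. Plotnikov, J. F. Toland, *Modelling nonlinear hydroelastic waves*, Philos. Trans. R. Soc. A 369 (2011).

[S] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[WY] L. Wan, J. Yang, *Low regularity well-posedness for two-dimensional hydroelastic waves*, arXiv:2512.22040.

[WaY] Z. Wang, J. Yang, *Energy estimates and local well-posedness of 3D interfacial hydroelastic waves between two incompressible fluids*, J. Differential Equations 269 (2020).

[Y] J. Yang, *Cubic lifespan of two-dimensional hydroelastic waves*, MR4846707.
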